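\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\tP}{\widetilde{\mathbf P}}
\newcommand{\bm}{\mathbf m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\dist}{\operatorname{dist}}

\title{Ergodicity of generic convex billiards\\ in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the billiard in a convex body of $\R^n$, $n\ge3$, with a positively curved $C^2$ boundary, and prove that the billiard map is weakly mixing for a dense $G_\delta$ set of such bodies. In particular, there are ergodic billiards arbitrarily $C^2$-close to the ball.
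\end{abstract}

\section{Introduction}

A particle that moves freely inside a smooth convex body and reflects elastically off the boundary need not equidistribute. The billiard in an ellipsoid is integrable. Lazutkin \cite{La} has shown that no sufficiently smooth, positively curved planar table is ergodic, and Kovachev and Popov \cite{KoP} have found invariant tori of positive measure in higher dimensions, near non-degenerate elliptic closed geodesics of the boundary. These results need many derivatives. The billiard map is already a diffeomorphism when the boundary is $C^2$ and positively curved, and one may ask whether the ergodic hypothesis holds for a typical body in this class. To our knowledge, it was not known to hold for a single one.

The known ergodic tables without dispersing walls are of a different kind. The stadium of Bunimovich \cite{Bu} has flat sides and discontinuous curvature, the tables of Kerckhoff, Masur and Smillie \cite{KMS} are polygons, and the higher-dimensional examples of \cite{BR,BD} have flat faces and edges. For generic convex bodies, the closest result we know is due to Bessa, Del Magno, Lopes Dias, Gaiv\~ao and Torres \cite{BDLGT}: the topological entropy is positive on a $C^2$-open and dense set of smooth bodies. There is also the genericity theory of arbitrary conservative maps, see \cite{OU,BC,ACW}. It relies on perturbations supported in small balls of the phase space. These are not available for billiards, since a dent in the boundary acts on every ray that hits it, whatever its direction.

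We prove here that in dimension $n\ge3$ the billiard in a $C^2$-generic convex body is ergodic, and even weakly mixing. The method comes from the stochastic acceleration problem. Kesten and Papanicolaou \cite{KP} have observed that a frozen random medium acts on a particle as a fresh noise until the particle comes close to its own past. Komorowski and Ryzhik \cite{KR} have shown that self-intersections need not be excluded altogether. One separates the transversal ones from the tangential ones, which are returns in the phase space and hence much rarer, and one only bounds the time spent near the past.

We cover a smooth body with small random dents of many sizes. The smallest dents are not revisited for a long time and act as a true noise. They are far too weak to mix the phase space by themselves. The larger dents are revisited many times, and what we control is the frequency of these returns. The dichotomy of \cite{KR} is what makes this possible. A transversal self-intersection is destroyed by tilting the boundary at a neighboring impact. A tangential one confines a whole segment of the trajectory to a small subset of the phase space, and is unlikely because the Liouville measure is preserved. The remaining work is to convert the bound on the returns into mixing, with no information on the unperturbed dynamics away from the grazing rays.

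The planar case is exactly borderline for our argument, and we prove nothing about it.

Section \ref{s2} describes the random boundary and states the main result, Theorem \ref{main}. In Section \ref{s3} we introduce a Markovian modification of the dynamics and estimate the self-intersections. Section \ref{s4} is devoted to Proposition \ref{HS}, a smoothing estimate for the modified dynamics. We return to the true dynamics and prove Theorem \ref{main} in Section \ref{s5}. The geometric lemmas are proved in the appendices.

\section{Preliminaries and the main result}\label{s2}

\subsection{The notation}

Let $d=n-1\ge2$ and let $\Sp$ be the unit sphere in $\R^n$. We write $\|\cdot\|_i$ for the norm of $C^i(\Sp)$. A norm without a subscript is the $L^2$ norm or the corresponding operator norm. Convex bodies with a positively curved $C^2$ boundary are described by their support functions, which form the open set
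\[
\mathcal K:=\{h\in C^2(\Sp):\ \nabla^2h+hI>0\}.
\]
The point of the body $K_h$ with the outer normal $x\in\Sp$ is $X_h(x)=h(x)x+\nabla h(x)$, and $DX_h=\nabla^2h+hI$.

An oriented line is a pair $\ell=(v,p)\in\R^{2n}$ with $v\in\Sp$ and $p\perp v$. The lines carry the measure $d\mu=dv\,dp$. The \emph{depth} of a line in $K_h$ is
\[
D_h(\ell):=\min\{h(x)-p\cdot x:\ x\in\Sp,\ x\perp v\},
\]
and $\cL_h:=\{D_h>0\}$ is the set of lines that meet the interior of $K_h$. A line $\ell\in\cL_h$ leaves $K_h$ at the point $y=X_h(x)$, where $x$ is the unique unit vector with $X_h(x)\in\ell$ and $v\cdot x>0$. We call $x$ the \emph{impact} and $\theta_h(\ell):=v\cdot x$ the \emph{angle}. In these coordinates
\begin{equation}\label{mu}
d\mu=(v\cdot x)\det DX_h(x)\,dx\,dv.
\end{equation}
The billiard map $T_h$ reflects $\ell$ in the tangent plane at $y$. We extend it by the identity outside $\cL_h$. It is a bijection that preserves $\mu$, and the reversal $(v,p)\mapsto(-v,p)$ conjugates it to its inverse.

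A \emph{path} is a sequence $\ell_j=(v_j,p_j)=T_{h_j}\ell_{j-1}$, where the body may depend on $j$. We denote by $x_j$, $y_j$, $\theta_j$ the impact, the point and the angle of the reflection that takes $\ell_{j-1}$ to $\ell_j$. Since $v_j\cdot x_j=-\theta_j$ and $v_j\cdot x_{j+1}=\theta_{j+1}$, we have
\begin{equation}\label{refl}
v_{j-1}-v_j=2\theta_jx_j,\qquad |x_{j+1}-x_j|\ge\theta_j+\theta_{j+1}.
\end{equation}

\subsection{The random boundary}

Fix $h_*\in\mathcal K\cap C^\infty(\Sp)$. We work on the set $\cX$ of lines that meet a fixed large ball around $K_{h_*}$, and normalize $\mu$ so that $\mu(\cX)=1$. Let $J$ be a large perfect cube and let $A=A(n)$ be an integer that will be fixed in Section \ref{s42}. We set
\begin{equation}\label{par}
\begin{gathered}
r_k=2^{-k},\qquad k_0=\lceil(A+10)\log_2J\rceil,\qquad\delta=J^{-d-4},\qquad N=J^A,\qquad M=JN,\\
s=2^{-J^{1/3}},\qquad\rho=s^{2/3},\qquad m_*=s^{-2d-6}.
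\end{gathered}
\end{equation}
The constants $C,c>0$ do not depend on $J$, and all statements are meant for $J$ large enough. The letter $W$ stands for any quantity of the form $\exp(C\log^2J)$. It absorbs the powers of $J$, and $Ws^\gamma\to0$ for each $\gamma>0$.

For $k_0\le k\le J$ let $Z_k$ be a maximal $(r_k/J)$-separated subset of $\Sp$. We regard these sets as disjoint sets of indices. To $z\in Z_k$ we attach the cap $U_z=\{x\in\Sp:|x-z|<4r_k\}$ and a \emph{coefficient} $\omega_z$, uniformly distributed in the unit ball of $z^\perp$. The coefficients are independent, and $\mathbb P$, $\E$ denote the corresponding probability and expectation. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. We define
\begin{equation}\label{h}
h^\omega(x):=h_*(x)+\delta\sum_{k=k_0}^Jr_k\sum_{z\in Z_k}\chi\left(\frac{|x-z|}{r_k}\right)\omega_z\cdot x.
\end{equation}
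The term with a given $k$ is called the \emph{layer} $k$. Its $C^i$ norm is at most $CJ^{-4}r_k^{2-i}$, $i=0,1,2$. Hence $\|h^\omega-h_*\|_2\le CJ^{-3}$, and the radii of curvature of the bodies \eqref{h} are bounded above and below uniformly. Until Section \ref{s53} all bodies are of the form \eqref{h}, with some values of the coefficients.

The effect of one coefficient is simple. On $\{|x-z|\le3r_k\}$ it translates $X_h(x)$ by $\delta r_k\omega_z$, and outside $U_z$ it does not change $X_h$. In particular, a reflection with an impact outside $U_z$ is unchanged when $\omega_z$ is changed. We refer to this fact as \emph{locality}.

\subsection{The main result}

\begin{theorem}\label{main}
Let $n\ge3$. There exists a dense $G_\delta$ subset of $\mathcal K$ such that, for every $h$ in it, the billiard map $T_h$ is weakly mixing on $(\cL_h,\mu)$.
\end{theorem}

For these bodies the billiard flow, a suspension of $T_h$, is ergodic, so almost every trajectory is equidistributed in $K_h\times\Sp$. Theorem \ref{main} follows by a category argument from the next statement.

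\begin{theorem}\label{random}
Let $\psi$ be continuous, with a compact support in $\cL_{h_*}$ and $\int\psi\,d\mu=0$. Let $\phi:\cX\to[0,1]$ be measurable, and let $\tau$ be uniformly distributed on $\{m_*+1,\dots,2m_*\}$, independently of $\omega$. Then
\[
\lim_{J\to\infty}\E\left[\left(\int\psi\cdot\phi\circ T_{h^\omega}^{\tau}\,d\mu\right)^2\right]=0.
\]
\end{theorem}

The proof goes as follows. Up to the time $2m_*$ a typical orbit never revisits a cap of the layer $J$. We may therefore renew this layer at each reflection, and obtain a Markov chain. The other layers amplify the noise, and after $N$ steps the transition operator has effective rank at most $W\rho^{-d}$, once the paths that come within $\rho$ of their past are cut off. These paths have measure at most $W\rho^d$. Suppose that the chain has a non-trivial almost invariant set. Resampling one dent of size $s$ would make this set leak through that dent only. A system of low rank has few such bottlenecks, while the resampled system has the same law as the original one. This gives a contradiction provided that the rank is smaller than the number $s^{-d}$ of disjoint dents, and the paths that were cut off do not fill the $s$-neighborhood of a hypersurface. We thus need
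\[
\rho^{-d}\ll s^{-d},\qquad\rho^d\ll s.
\]
These two conditions are compatible exactly when $d\ge2$.

\section{The modified dynamics}\label{s3}

\subsection{Geometric properties of the paths}

We collect first three geometric facts. By reversal, each of them also holds for the paths run backward.

\begin{lemma}\label{stab}
(i) For $\ell\in\cL_h$, both $D_h(\ell)$ and $D_h(T_h\ell)$ lie between $c\theta_h(\ell)^2$ and $C\theta_h(\ell)^2$.

(ii) If $\theta_h(\ell)\ge\theta$ and $\theta_{\tilde h}(\tilde\ell)\ge\theta$, then the two reflections satisfy
\begin{align}
|y-\tilde y|&\le C\theta^{-1}\big(|\ell-\tilde\ell|+\|h-\tilde h\|_0\big),\label{st0}\\
|x-\tilde x|+|T_h\ell-T_{\tilde h}\tilde\ell|&\le C\theta^{-1}\big(|\ell-\tilde\ell|+\|h-\tilde h\|_1\big).\label{st1}
\end{align}
If $\theta_h(\ell)\ge\theta$ and $|\ell-\tilde\ell|+\|h-\tilde h\|_1\le c\theta^2$, then $\tilde\ell\in\cL_{\tilde h}$ and $\theta_{\tilde h}(\tilde\ell)\ge\theta/2$.

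(iii) If $\theta_{j+1}\ge\theta$ and $\|h_j-h_{j+1}\|_0\le c\theta^2$, then $y_{j+1}-y_j=Sv_j$ with $S\ge c\theta$.
\end{lemma}

Let $G_i:=\{D_{h_*}\ge J^{-i/3}\}$, so that $G_1\subset G_2\subset G_3$. Within a bounded number of steps from $G_3$ all angles are at least $cJ^{-1/2}$, and the factor $C\theta^{-1}$ above is at most $J$. The next lemma keeps the paths away from the grazing rays.

\begin{lemma}\label{barrier}
If a path has $\ell_0\in G_i$, with $i=1$ or $2$, then $\ell_j\in G_{i+1}$ for all $|j|\le M+1$.
\end{lemma}

The third lemma describes the randomness produced by one, two or three consecutive dents.

\begin{lemma}\label{kick}
Let $q\in\{1,2,3\}$ and $q'=\max(q,2)$. Fix a line $\ell_0$, bodies $h_1,\dots,h_{q'}$ with $\|h_i-h_j\|_0\le c\theta^2$, and centers $z_i\in Z_{k_i}$, $i\le q$, with $r_{k_i}\le c\theta^3$. Replace the coefficient of $h_i$ at $z_i$ by $a_i$, where $a_1,\dots,a_q$ are independent and uniform. Let $E$ be the event that $\theta_i\ge\theta$ for $i\le q'$ and $|x_i-z_i|\le r_{k_i}$ for $i\le q$.

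(i) If $q=1$, then $\mathbb P[E,\ |x_2-x|\le t]\le(\delta\theta)^{-C}(t/r_{k_1})^d$ for all $x\in\Sp$, $t>0$.

(ii) If $q=2$ or $3$, then $\mathbb P[E,\ \ell_q\in B]\le(\delta\theta)^{-C}(r_{k_1}r_{k_q})^{-d}\mu(B)$ for each Borel set $B$.

(iii) If $q=2$, then on $E$ the vector $(\delta r_{k_1}a_1,\delta r_{k_2}a_2)$ is a $C\theta^{-3}$-Lipschitz function of $\ell_2$.
\end{lemma}

In the applications, $a_i$ may also enter the bodies used at other reflections. Those reflections will then lie outside $U_{z_i}$, so that by locality we may set $a_i=0$ in them. Lemmas \ref{stab} and \ref{kick} are proved in Appendix \ref{appA}, and Lemma \ref{barrier} in Appendix \ref{appB}.

\subsection{The dynamics with a renewed boundary}

We denote by $\bP=\mathbb P\otimes\mu$ the law of the true orbit $\ell_j=T_{h^\omega}^j\ell_0$. It is stationary and invariant under reversal. Let $\cF$ be the $\sigma$-algebra generated by the layers $k<J$. The modified dynamics keeps these layers and uses an independent copy of the layer $J$ at each reflection. Given $\cF$, it is a Markov chain with the invariant measure $\mu$ and the transition operator
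\[
Pf(\ell)=\E[f(T_{h^\omega}\ell)\,|\,\cF].
\]
We write $\tP$ for the law of this chain, with $\ell_0$ distributed according to $\mu$, averaged over $\cF$. The two dynamics are compared by the following version of the principle of \cite{KP}.

\begin{lemma}\label{fresh}
Consider finitely many finite paths, run forward or backward from given lines, and split their reflections into groups. In the first model all reflections use the same random layers $l,\dots,l'$. In the second, each group uses its own independent copy of these layers. The other layers are prescribed for each reflection. Then the laws of the paths in the two models coincide on the event that all reflections take place and the impacts from different groups are at least $8r_l$ apart.
\end{lemma}
{\bf Proof.} For a group $g$, let $I_g$ be the set of centers $z$ in the layers $l,\dots,l'$ such that $U_z$ contains an impact from $g$. On the event in question the sets $I_g$ are disjoint. Fix disjoint sets $I_g^0$. By locality, the event $\{I_g=I_g^0\text{ for all }g\}$, and the paths on it, are determined by the coefficients that each group $g$ uses at $I_g^0$. These coefficients have the same joint law in the two models. $\Box$

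\subsection{The estimate of the self-intersections}

\begin{proposition}\label{return}
For all $m\ge1$, $\theta\in(0,1]$ and $t\ge r_J$ we have
\begin{equation}\label{ret}
\bP\left[|x_m-x_0|\le t,\ \min_{0\le j\le m}\theta_j\ge\theta\right]\le\exp\left\{C\log^2(mJ/\theta)\right\}t^d.
\end{equation}
\end{proposition}
The proof is an induction on the length of the loop, in the spirit of Kaloshin and Hunt \cite{KH}. The invariance of $\mu$ allows us to shorten the loop by a fixed factor at each step.

\medskip
{\bf Proof.} Denote the event in \eqref{ret} by $E_m(t,\theta)$, and let $w(m,\theta)$ be the supremum of $t^{-d}\bP[E_i(t,\theta)]$ over $1\le i\le m$ and $t\ge r_J$. By \eqref{refl}, $w(1,\theta)\le\theta^{-d}$. For $m\ge2$ we set
\[
\varrho_+=\min_{0\le j\le m-2}|x_{m-1}-x_j|,\qquad\varrho_-=\min_{2\le j\le m}|x_1-x_j|,
\]
and $E_m^*(t,\theta)=E_m(t,\theta)\cap\{\varrho_+\le t,\ \varrho_-\le t\}$. This event plays the role of a tangential self-intersection: both ends of the last segment of the loop are close to earlier impacts, and both ends of the first segment are close to later ones.

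Let $L=(J/\theta)^{A+11}$. If $Lt<\varrho\le2$, there is a unique $k\in[k_0,J]$ with $Lr_k\le\varrho<2Lr_k$. We call it the layer associated with $\varrho$. It satisfies $t/2<r_k\le c\theta^3$.

\emph{The transversal self-intersections.} We claim that
\begin{equation}\label{transv}
t^{-d}\bP[E_m(t,\theta)]\le L^C\sup_{t'\ge r_J}(t')^{-d}\bP[E_m^*(t',\theta/2)].
\end{equation}
The part of $E_m(t,\theta)$ where $\max(\varrho_+,\varrho_-)\le Lt$ lies in $E_m^*(Lt,\theta)$. On the rest we may assume that $\varrho_+\ge\varrho_-$, by reversal and at the cost of a factor $2$. Fix $k$ and $z\in Z_k$, write $r=r_k$, and let $E$ be the part of this event on which $k$ is associated with $\varrho_+$ and $|x_{m-1}-z|\le r$.

Condition on $\ell_{-1}$ and on all coefficients but $\omega_z$, and suppose that $E$ holds for some value of $\omega_z$. Then $x_0,\dots,x_{m-2}$ lie outside $U_z$, so they and $\ell_{m-2}$ do not depend on $\omega_z$. By Lemma \ref{kick}(i), the conditional probability of $E$ is at most $L^C(t/r)^d$. By Lemma \ref{stab}, a change of $\omega_z$ moves $x_{m-1}$ and $x_m$ by at most $Cr\theta^{-2}\le Lr/4$ and leaves their angles above $\theta/2$. Hence, for \emph{every} value of $\omega_z$, the event $E_m^*(3Lr,\theta/2)$ holds and $|x_{m-1}-z|\le Lr$. Therefore
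\[
\bP[E]\le L^C(t/r)^d\,\bP\left[E_m^*(3Lr,\theta/2),\ |x_{m-1}-z|\le Lr\right].
\]
At most $C(LJ)^d$ centers $z$ satisfy the last condition at the same time. Summing over $z$ and $k$ we obtain \eqref{transv}.

\emph{The tangential self-intersections.} For $m\le10$ we use the obvious bound $\bP[E_m^*(t,\theta)]\le m\,w(m-1,\theta)t^d$. For $m>10$ we claim that
\begin{equation}\label{tang}
\bP[E_m^*(t,\theta)]\le(mL)^Cw(3m/4,\theta/2)\,t^d.
\end{equation}
The probability that two impacts at most $3m/4$ steps apart are within $Lt$ of each other, all angles being at least $\theta$, obeys this bound. We discard this event. Then $x_{m-1}$ is within $t$ of some $x_i$ with $i<m/4$, and $x_1$ is within $t$ of some $x_{i'}$ with $i'>3m/4$. Let $u=\lfloor m/2\rfloor$, and let $\varrho>Lt$ be the distance from $\{x_u,x_{u+1}\}$ to the other impacts among $x_0,\dots,x_m$. Suppose that it is attained at $x_j$. We treat the case $j<u$. The case $j>u+1$ is the same after reversal, with $i'$ in place of $i$.

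Fix $i$, $j$, the layer $k$ associated with $\varrho$, and centers $z_1,z_2\in Z_k$ within $r=r_k$ of $x_u$ and $x_{u+1}$. Call the resulting event $E$. Condition on $\ell_{-1}$ and on all coefficients but $\omega_{z_1},\omega_{z_2}$, and suppose that $E$ holds for some values of these two. Then the orbit up to $\ell_{u-1}$, and in particular $y_0$ and $y_i$, do not depend on them. On $E$, the points $y_{m-1},y_m\in\ell_{m-1}$ are within $Ct$ of $y_i,y_0$, and they are at least $c\theta$ apart. Thus $\ell_{m-1}$ lies in a fixed set $B$ with $\mu(B)\le(Ct/\theta)^{2d}$. Moreover, by locality, $\ell_{m-1}=T_\circ^{m-u-2}\ell_{u+1}$ on $E$, where $T_\circ$ is the billiard map with $\omega_{z_1}=\omega_{z_2}=0$. Since $T_\circ$ preserves $\mu$, the line $\ell_{u+1}$ lies in a fixed set of measure $\mu(B)$. By Lemma \ref{kick}(ii), the conditional probability of $E$ is at most $L^C(t/r)^{2d}$.

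As before, for all values of the two coefficients, $x_j$ is within $3Lr$ of $x_u$ or $x_{u+1}$, the angles $\theta_j,\dots,\theta_{u+1}$ are at least $\theta/2$, and $z_1,z_2$ are within $Lr$ of $x_u,x_{u+1}$. The sum of $\bP[E]$ over $z_1,z_2$ is therefore at most
\[
L^C(t/r)^{2d}\,w(3m/4,\theta/2)\,r^d\le L^Cw(3m/4,\theta/2)\,t^d,
\]
because $t<2r$. Summing over $i,j,k$ gives \eqref{tang}.

Together, \eqref{transv} and \eqref{tang} give $w(m,\theta)\le(mJ/\theta)^Cw(m',\theta/4)$, where $m'=m-1$ for $m\le10$ and $m'=\max(10,\lfloor3m/4\rfloor)$ otherwise. We reach $m=1$ after at most $C\log(2m)$ iterations, and \eqref{ret} follows. $\Box$

\medskip
Lemmas \ref{barrier} and \ref{fresh} transfer this estimate to the modified dynamics:
\begin{equation}\label{retchain}
\tP\left[\ell_0\in G_2,\ |x_i-x_j|<\rho\text{ for some }-M<i<j\le M+1\right]\le W\rho^d.
\end{equation}
Indeed, when $\ell_0\in G_2$ all these reflections take place with angles at least $1/J$, and the event that they are $\rho$-separated has the same probability under $\tP$ and $\bP$.

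\subsection{The effect of one dent on almost invariant functions}

A path $(\ell_0,\dots,\ell_j)$ is \emph{regular} if all its lines lie in $G_3$ and its impacts are at least $\rho$ apart. We introduce the $\cF$-measurable cut-off operator
\[
Hf(\ell):=\E\left[f(\ell_N)\,\mathbf 1\{(\ell_0,\dots,\ell_N)\text{ is regular}\}\,\big|\,\cF,\ \ell_0=\ell\right],
\]
where the path follows the modified dynamics. Our main technical estimate concerns its Hilbert--Schmidt norm.

\begin{proposition}\label{HS}
We have $\E\|H\|_{HS}^2\le W\rho^{-d}$.
\end{proposition}

We postpone the proof to Section \ref{s4} and derive the consequence that we need. Let $Z$ be the set of centers of the layer with $r_k=s$. Given $\cF$, let $\bm$ be the law of $(\ell_0,\ell_1)$ for the stationary chain. For $z\in Z$, let $\bm^{z,a}$ be the same law after $\omega_z$ has been replaced by $a$. The pairs $(z,a)$ carry the uniform probability.

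\begin{proposition}\label{dent}
There is an $\cF$-measurable set of pairs $(z,a)$, called good, with the following properties. The expected proportion of the pairs that are not good is at most $Ws^{1/15}$. For every good pair and all measurable functions $u_j:\cX\to[0,1]$ we have
\begin{equation}\label{nojump}
\int_{\ell_0\in G_1}|u_{j+1}(\ell_1)-u_j(\ell_0)|\,d\bm^{z,a}\le C\big(M^2s^{d+6/5}+\eta\big),\qquad j=-1,0,
\end{equation}
where
\[
\eta:=\sum_{|j|\le2M+1}\int|u_{j+1}(\ell_1)-u_j(\ell_0)|\,d\bm.
\]
\end{proposition}
The proof counts bottlenecks, as in the uniqueness argument of Burton and Keane \cite{BK}. The numbers $\lambda_z$ below are leverage scores, cf.\ \cite{SS}.

\medskip
{\bf Proof.} We first attach two numbers to each $z\in Z$ and each realization of the layers $k<J$. The singular value decomposition gives $H=H'+H''$, with $\|H''\|\le1/2$ and $\operatorname{rank}H'\le4\|H\|_{HS}^2$. Hence $F:=H^J-(H'')^J$ satisfies
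\begin{equation}\label{rank}
\operatorname{rank}F\le4J\|H\|_{HS}^2,\qquad\|H^J-F\|\le2^{-J}.
\end{equation}
Set $\pi_+=H^J1$ and $\pi_-=(H^*)^J1$. These functions take values in $[0,1]$. For $i=1,2$, let $\mathcal V_i\subset L^2(\bm)$ be the space of the functions
\[
\mathbf 1_{G_i}(\ell_0)\left[\pi_-(\ell_0)f(\ell_1)-\pi_+(\ell_1)g(\ell_0)\right],\qquad f\in\operatorname{Ran}F,\quad g\in\operatorname{Ran}F^*.
\]
By \eqref{refl}, the impact $x_1$ is a function of $(\ell_0,\ell_1)$. Let $\lambda_z$ be the sum of $\int_{x_1\in U_z}e^2\,d\bm$ over the elements $e$ of orthonormal bases of $\mathcal V_1$ and of $\mathcal V_2$. Then
\begin{equation}\label{lev}
\int_{x_1\in U_z}\xi^2\,d\bm\le\lambda_z\|\xi\|^2,\qquad\xi\in\mathcal V_1\cup\mathcal V_2.
\end{equation}
Let $\varepsilon_z$ be the probability, given $\cF$, that $x_1\in U_z$ and the event in \eqref{retchain} occurs.

Each point of $\Sp$ lies in a proportion at most $Cs^d$ of the caps $U_z$. By \eqref{rank}, Proposition \ref{HS} and \eqref{retchain}, and since $d\ge2$,
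\[
\frac1{|Z|}\sum_z\E\lambda_z\le Ws^d\rho^{-d}\le Ws^{2/3},\qquad\frac1{|Z|}\sum_z\E\varepsilon_z\le Ws^d\rho^d\le Ws^{d+4/3}.
\]
We call $(z,a)$ good if $\lambda_z\le s^{3/5}$ and $\varepsilon_z\le s^{d+6/5}$ after $\omega_z$ has been replaced by $a$. For a uniform $a$ this replacement preserves the law of the layers. The first claim thus follows from Markov's inequality.

Fix a good pair. In the rest of the proof the chain, $H$, $\pi_\pm$, $\mathcal V_i$, $\lambda_z$ and $\varepsilon_z$ refer to the layers after the replacement. It suffices to treat $\{0,1\}$-valued functions $u_j$, as one may apply the result to $\mathbf 1\{u_j>b\}$ and integrate over $b\in[0,1]$. Set
\[
\beta_j^{(i)}:=\int_{\ell_0\in G_i}|u_{j+1}(\ell_1)-u_j(\ell_0)|\,d\bm^{z,a}.
\]
By locality, $\bm^{z,a}$ and $\bm$ coincide on $\{\ell_0\in G_3,\ x_1\notin U_z\}$. In particular, by \eqref{mu},
\begin{equation}\label{beta3}
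\beta_j^{(3)}\le Cs^d+\eta,\qquad|j|\le2M+1.
\end{equation}

Let $i\in\{1,2\}$, and let $\mathcal R$ be the event that the $J$ blocks of length $N$ preceding $\ell_0$ and the $J$ blocks following $\ell_1$ are all regular. By the Markov property,
\begin{align*}
\xi&:=\mathbf 1_{G_i}(\ell_0)\,\E\left[\big(u_{M+1}(\ell_{M+1})-u_{-M}(\ell_{-M})\big)\mathbf 1_{\mathcal R}\,\big|\,\ell_0,\ell_1\right]\\
&\phantom{:}=\mathbf 1_{G_i}(\ell_0)\left[\pi_-(\ell_0)\,H^Ju_{M+1}(\ell_1)-\pi_+(\ell_1)\,(H^*)^Ju_{-M}(\ell_0)\right].
\end{align*}
The first line and Lemma \ref{barrier} give $\|\xi\|^2\le\sum_{|j|\le M}\beta_j^{(i+1)}$. The second line and \eqref{rank} show that $\xi$ is within $2^{1-J}$ of $\mathcal V_i$. Hence, by \eqref{lev},
\[
\int_{x_1\in U_z}\xi^2\,d\bm^{z,a}\le2\lambda_z\sum_{|j|\le M}\beta_j^{(i+1)}+C4^{-J}.
\]
Suppose now that $\ell_0\in G_i$ and $x_1\in U_z$. Outside an event of probability $\varepsilon_z$, the event $\mathcal R$ holds and no other impact lies in $U_z$, as $\rho>8s$. Outside a further event of probability at most $\eta$, the value $u_j(\ell_j)$ does not change at any of those other impacts. Therefore
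\[
\int_{\ell_0\in G_i,\ x_1\in U_z}\big(\xi-u_1(\ell_1)+u_0(\ell_0)\big)^2d\bm^{z,a}\le C(\varepsilon_z+\eta).
\]
The difference $u_1(\ell_1)-u_0(\ell_0)$ takes the values $0,\pm1$, so the last two estimates bound $\beta_0^{(i)}$. After a shift in time we obtain
\[
\beta_j^{(i)}\le C\Big(\lambda_z\sum_{|j'-j|\le M}\beta_{j'}^{(i+1)}+\varepsilon_z+\eta+4^{-J}\Big),\qquad|j|\le M+1.
\]
We use this first with $i=2$ and \eqref{beta3}, and then with $i=1$. Since $M\lambda_z\le Ms^{3/5}\le1$, the result is \eqref{nojump}. $\Box$

\section{The proof of Proposition \ref{HS}}\label{s4}

In this section we follow two paths, $\ell_j$ and $\ell_j'$, whose bodies at each time differ only in the layer $J$. We write
\[
t_j:=\max(|\ell_j-\ell_j'|,r_J),\qquad\Delta_j:=|x_j-x_j'|.
\]
As long as the angles are at least $cJ^{-1/2}$, Lemma \ref{stab} gives
\begin{equation}\label{pair}
J^{-1}t_j\le t_{j+1}\le Jt_j,\qquad J^{-1}t_j\le\max(\Delta_j,\Delta_{j+1},r_J)\le Jt_j.
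\end{equation}

\subsection{The separation of two nearby paths}

Fix $l\in[k_0,J)$ and the layers $k<l$. Consider the Markov chain $\Lambda_j=(\ell_j,\ell_j')$ in which the layers $l,\dots,J-1$ are renewed at each step and shared by the two paths, while the layer $J$ is renewed for each path separately. It preserves $\mu\otimes\mu$. Let $\Pi$ be its transition operator, and let
\[
\cD_b:=\{(\ell,\ell'):\ \ell\in G_3,\ |\ell-\ell'|\le br_l\}.
\]

\begin{lemma}\label{sep}
There is an integer $A_1$, depending only on $n$ and not on $A$, such that
\[
\|\Pi^3f\|^2\le(1-J^{-A_1})\|f\|^2
\]
for every $f\in L^2(\mu\otimes\mu)$ that vanishes outside $\cD_1$.
\end{lemma}
This is a nonlinear form of the $L^2$ argument for the growth of random matrix products, which goes back to Furstenberg \cite{Fu}.

\medskip
{\bf Proof.} All exponents of $J$ in this proof depend only on $n$. Consider the stationary chain $\Lambda_0,\dots,\Lambda_3$. As each map preserves $\mu$, the renewed coefficients are independent of $\Lambda_3$, as well as of $\Lambda_0$. Suppose that $\Lambda_3\in\cD_2$, and write $t=t_3$. All angles are then at least $cJ^{-1/2}$. By \eqref{st1}, if $\Lambda_0$ or $\Lambda_3$ is kept fixed, then
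\begin{equation}\label{move}
\text{changing the layers }k,\dots,J\text{ moves each impact by at most }CJ^{-1}r_k\le r_k/2.
\end{equation}

We claim that, for a suitable $C_1$, the following two properties hold with probability at least $1/2$ given $\Lambda_3$:

(a) either $t\le J^{C_1}r_J$, or $\min(\Delta_j,\Delta_{j+1})\ge J^{-C_1}t$ for $j=1$ or $j=2$;

(b) for $j=1,2,3$, each renewed coefficient used at $x_j'$ has norm at most $1-J^{-d-2}$.

\noindent Indeed, given the layers before $k$, only $CJ^d$ caps of the layer $k$ can contain $x_j'$, by \eqref{move}. So (b) fails with probability at most $C/J$. For (a), let $t>J^{C_1}r_J$. Then $\max(\Delta_2,\Delta_3)\ge J^{-2}t$ by \eqref{pair}. Choose $k\in[l,J)$ with $r_k\le J^{-3}t<2r_k$. Given the layers before $k$, we may pick by \eqref{move} an index $j\in\{2,3\}$ and $z\in Z_k$ such that $|x_j'-z|\le r_k$ and $\Delta_j\ge6r_k$, whatever the remaining coefficients are. The unprimed path does not depend on the coefficient at $z$ used at time $j$. Lemma \ref{kick}(i), applied backward, shows that $\Delta_{j-1}<J^{-C_1}t$ has probability at most $J^{C-dC_1}\le1/4$. This proves the claim.

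Now define $k$ as a function of $\Lambda_0$ by $k=\min(J,\lceil\log_2(J^{C_1+4}/t_0)\rceil)$. By \eqref{pair}, we have $k\ge l$ and $J^{-C}t\le r_k\le t$. If $k<J$, then $r_k\le J^{-C_1-1}t$, so that the first alternative in (a) fails. Using \eqref{move}, choose $z_1,z_2,z_3\in Z_k$, as functions of $\Lambda_0$ and of the layers before $k$, so that $|x_j'-z_j|\le r_k$ for all values of the remaining coefficients. For $j=1,2$, let $\Lambda_3^j$ be the value of $\Lambda_3$ after we resample two coefficients, keeping $\Lambda_0$ fixed: the one at $z_j$ used at time $j$ and the one at $z_{j+1}$ used at time $j+1$. If $k=J$ we resample those of the primed path. For the values of $\Lambda_0$ from which $\cD_2$ cannot be reached we resample nothing. Conditioning on more variables decreases the mean conditional variance, hence
\[
\mathcal E:=\|f\|^2-\|\Pi^3f\|^2=\E\operatorname{Var}(f(\Lambda_3)\,|\,\Lambda_0)\ge\tfrac12\E\big(f(\Lambda_3)-f(\Lambda_3^j)\big)^2,\qquad j=1,2.
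\]

When (a) and (b) hold, one of the two resamplings leaves $\ell_3$ unchanged. By Lemmas \ref{stab} and \ref{kick}(iii), it makes $\ell_3'$ a bi-Lipschitz function of the $2d$ resampled parameters, which multiplies distances by a factor between $J^{-C}t$ and $J^Ct$. By (b) and the invariance of domain, the law of the new line dominates $J^{-C}t^{-2d}\mu$ on the ball of radius $J^{-C_2}t$ around the old one. Consequently, with $t=\max(|\ell-\ell'|,r_J)$,
\begin{equation}\label{dir}
\int_{\cD_2}t^{-2d}\int_{|\ell''-\ell'|\le J^{-C_2}t}\big(f(\ell,\ell')-f(\ell,\ell'')\big)^2d\mu(\ell'')\,d\mu(\ell)\,d\mu(\ell')\le J^C\mathcal E.
\end{equation}

Finally, let $\kappa=J^{-C_2}/10$ and consider the dilation $\Theta(\ell,\exp_\ell\xi)=(\ell,\exp_\ell((1+\kappa)\xi))$, where $\exp$ refers to the metric induced from $\R^{2n}$. It maps $\cD_1$ injectively into $\cD_2$, with a Jacobian between $1+\kappa$ and $2$. Hence the norm of $f\circ\Theta$ in $L^2(\cD_1)$ is at most $(1+\kappa)^{-1/2}\|f\|$, and
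\[
c\kappa^2\|f\|^2\le\int_{\cD_1}(f-f\circ\Theta)^2\,d\mu\,d\mu.
\]
The balls in \eqref{dir} that correspond to a pair and to its image under $\Theta$ share a ball of radius $J^{-C_2}t/2$. We compare both values of $f$ with $f(\ell,\ell'')$ and average over $\ell''$ in the common ball. This bounds the right side by $J^C\mathcal E$, and the lemma follows. $\Box$

\subsection{The estimate of the Hilbert--Schmidt norm}\label{s42}

We fix $A=A_1+2$. By Lemma \ref{kick}(ii), applied to the layer $J$, for $\ell\in G_3$ the measure $P^2(\ell,\cdot)$ has a density bounded by $J^Cr_J^{-2d}$. By \eqref{st1} run backward, two such measures can overlap only if their starting lines are within $r_J$ of each other. Therefore
\begin{equation}\label{HSA}
\E\|H\|_{HS}^2\le J^Cr_J^{-2d}\,\tP[\mathcal A].
\end{equation}
Here we run two copies of the modified dynamics from the same line $\ell_0=\ell_0'$, independently given $\cF$ and $\ell_0$. The event $\mathcal A$ says that both are regular up to the time $N-2$, and that $|\ell_{N-2}-\ell_{N-2}'|\le r_J$.

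Let $\varrho\ge\rho$ be the least distance between two impacts that belong to the same path, up to the time $N-2$. By symmetry we may assume that it is attained on the primed path. We split $\mathcal A$ according to the index $l$ for which
\[
J^{A+20}r_l\le\varrho<2J^{A+20}r_l.
\]
Note that $l\ge k_0$, and that $r_l/r_J$ exceeds every fixed power of $J$. There are two cases.

\emph{The paths stay together.} Suppose that $t_j\le r_l$ for all $j\le N-6$. Then $\Delta_j\le Jr_l$, so any two impacts made at different times up to $N-6$ are more than $8r_l$ apart, whichever paths they belong to. By Lemma \ref{fresh}, with one group for each time, we may replace the pair by the chain $\Lambda_j$. On $\{\ell_0\in G_3\}$ the density of $\Lambda_2$ is at most $J^Cr_J^{-4d}$. By Lemma \ref{sep}, the probability of this case is at most
\begin{equation}\label{case1}
J^Cr_J^{-4d}\big(1-J^{-A_1}\big)^{N/8}\le r_J^{2d}.
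\end{equation}

\emph{The paths separate.} Otherwise, let $i\le N-6$ be the first time with $t_i>r_l$. By \eqref{pair}, the distances $\Delta_i,\dots,\Delta_{i+3}$ are at most $J^4r_l$, and there is $j\in\{i,i+1\}$ such that
\[
\Delta_j\ge J^{-3}r_l,\qquad\max(\Delta_{j+1},\Delta_{j+2})\ge J^{-3}r_l.
\]
Let $q=2$ if $\Delta_{j+1}\ge J^{-3}r_l$, and $q=3$ otherwise. For each of the impacts $x_j,\dots,x_{j+q-1}$ we choose a layer $k$ and a center in $Z_k$ within $r_k$ of it. For the first and the last one we take the layer with $r_k\le J^{-4}r_l<2r_k$. For the middle one, when $q=3$, we take $k=\min(J,\lceil\log_2(6/\Delta_{j+1})\rceil)$. If this is $J$, we use the coefficient that belongs to the unprimed path at the time $j+1$. With these choices, each chosen coefficient acts at exactly one impact of the unprimed path and at no impact of the primed path.

Fix $j$, $q$, the layers and the centers, and let $E$ be the corresponding part of $\mathcal A$. It is contained in the event $E'$ that the primed path has the following properties up to the time $N-2$. It is regular, it has two impacts within $2J^{A+20}r_l$ of each other, and none of the chosen coefficients acts on it. Moreover, each chosen center, in a layer $k$ say, is within $J^{10}r_k$ of the primed impact with the same time index.

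Condition on $\ell_0$ and on all coefficients but the chosen ones. This determines $E'$ and, on $E'$, the line $\ell_{N-2}'$. If $E$ is possible, it also determines $\ell_{j-1}$. On $E$, the line $\ell_{N-2}$ is the image of $\ell_{j+q-1}$ under a fixed map that preserves $\mu$, namely the composition of the remaining reflections with the chosen coefficients set to zero. Hence $\ell_{j+q-1}$ lies in a fixed set of measure at most $Cr_J^{2d}$, and Lemma \ref{kick}(ii) gives
\[
\tP[E]\le J^C(r_J/r_l)^{2d}\,\tP[E'].
\]
A primed path belongs to at most $J^C$ of the events $E'$. By Lemma \ref{fresh} and Proposition \ref{return}, their union has probability at most $Wr_l^d$. The probability of the second case is thus at most
\begin{equation}\label{case2}
Wr_l^{-d}r_J^{2d}\le W\rho^{-d}r_J^{2d}.
\end{equation}
We sum \eqref{case1} and \eqref{case2} over $l$ and insert the result into \eqref{HSA}. This proves Proposition \ref{HS}. $\Box$

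\section{The proof of Theorems \ref{main} and \ref{random}}\label{s5}

\subsection{Mixing of the modified dynamics}

\begin{proposition}\label{mix}
Under the assumptions of Theorem \ref{random}, $\int\psi\,P^\tau\phi\,d\mu\to0$ in probability as $J\to\infty$.
\end{proposition}
{\bf Proof.} We apply Proposition \ref{dent} to $u_j=P^{\tau-j}\phi$. Since $u_j=Pu_{j+1}$,
\[
\int\big(u_{j+1}(\ell_1)-u_j(\ell_0)\big)^2d\bm=\|u_{j+1}\|^2-\|u_j\|^2.
\]
The average of the right side over $\tau$ telescopes and is at most $1/m_*$. Hence $\E\eta\le5Ms^{d+3}$. Call $z\in Z$ good if $(z,a)$ is good for at least three quarters of the values of $a$. With probability tending to one,
\begin{equation}\label{typ}
\eta\le s^{d+2},\quad\text{and the proportion of good }z\text{ is at least }1-1/J.
\end{equation}
Take any sequence $J\to\infty$ and any outcomes that satisfy \eqref{typ}, such that $u_0$ converges weakly to some $\bar u$. By weak compactness, it suffices to show that $\bar u$ is constant on $\cL_{h_*}$.

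We use on $\cL_{h_*}$ the coordinates $(x,v)$ of \eqref{mu}, and show first that $\bar u$ depends only on $x$. Let $\varphi(x,v)$ be a smooth function supported in $\{v\cdot x\ge b\}$, with $b>0$. The constants below may depend on $\varphi$, and the terms $o(\cdot)$ are uniform in $z$. We write $\sigma=\delta s$, and we let $R(x)=DX_{h_*}(x)$, a positive symmetric operator on $x^\perp$, extended by zero on $x$. Let $\bar h$ be $h^\omega$ without the layer $J$, and set
\[
\bar y_z=X_{\bar h}(z),\qquad c_z(\ell)=\chi\left(\frac{\dist(\ell,\bar y_z)}{\kappa s}\right),\qquad\Psi_z(\ell)=\varphi(z,v)\,c_z(\ell),
\]
with a small constant $\kappa=\kappa(b)>0$. The set $\mathcal N_z=\{v\cdot z\ge b/2,\ \dist(\ell,\bar y_z)\le5\kappa s\}$ contains the support of $\Psi_z$ and has measure $O(s^d)$. Its lines have depth at least $cb^2$.

Let $(z,a)$ and $(z,a')$ be good. The right side of \eqref{nojump} is $o(\sigma s^d)$. By Markov's inequality we can choose one realization of the layer $J$ such that the two resulting bodies $h$, $h'$, with the coefficients $a$, $a'$ at $z$, satisfy
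\[
\int_{G_1}\big(|u_1\circ T_h-u_0|+|u_1\circ T_{h'}-u_0|\big)d\mu=o(\sigma s^d).
\]
The map $\Phi=T_{h'}^{-1}T_h$ preserves $\mu$, and $u_1\circ T_{h'}\circ\Phi=u_1\circ T_h$. Therefore
\begin{equation}\label{Phi}
\int_{\mathcal N_z}|u_0\circ\Phi-u_0|\,d\mu=o(\sigma s^d).
\end{equation}

We now check that $\Phi$ is, to the leading order, a rotation about $\bar y_z$. Let $\ell\in\mathcal N_z$. Denote by $x,y$ the impact and the reflection point of $\ell$ on $K_h$, and by $x',y'$ those of $\Phi\ell$ on $K_{h'}$. If $\kappa$ is small, Lemma \ref{stab} gives $|x-z|\le s$, $|x'-x|\le C\sigma$ and $|y'-y|\le Cs\sigma$. Since $y'=X_h(x')+\sigma(a'-a)$ and $\|h-h_*\|_2\to0$, we obtain
\[
x'-x=\sigma w+o(\sigma),\qquad w:=R(z)^{-1}(a-a')\in z^\perp.
\]
The line $\Phi\ell$ is the image of $\ell$ under the reflections in the two tangent planes. Its direction is thus
\begin{equation}\label{rot}
v+2\sigma Y_w(z,v)+o(\sigma),\qquad Y_w(z,v):=(v\cdot z)w-(v\cdot w)z.
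\end{equation}
The signed distances from $\bar y_z$ to these planes are $g=h(x)-\bar y_z\cdot x$ and $g'=h'(x')-\bar y_z\cdot x'$. As $y-\bar y_z=R(z)(x-z)+o(s)$, we have $g=o(s)$ and
\begin{align*}
g'-g&=(y-\bar y_z)\cdot(x'-x)+\sigma(a'-a)\cdot x'+O(\sigma^2)\\
&=\sigma R(z)(x-z)\cdot w-\sigma R(z)w\cdot(x-z)+o(s\sigma)=o(s\sigma).
\end{align*}
The composition of the two reflections moves $\bar y_z$ by $2|g'x'-gx|=o(s\sigma)$. Hence $\Phi$ changes $\dist(\ell,\bar y_z)$ by $o(s\sigma)$, and $c_z\circ\Phi=c_z+o(\sigma)$ on $\mathcal N_z$. The same estimates hold for $\Phi^{-1}$, so $\Psi_z\circ\Phi$ is also supported in $\mathcal N_z$. By \eqref{Phi},
\[
\int u_0\,(\Psi_z\circ\Phi-\Psi_z)\,d\mu=\int(u_0-u_0\circ\Phi)\,\Psi_z\circ\Phi\,d\mu=o(\sigma s^d).
\]
In view of \eqref{rot}, this means that
\begin{equation}\label{local}
s^{-d}\int u_0(\ell)\,c_z(\ell)\,Y_w(z,v)\cdot\nabla_v\varphi(z,v)\,d\mu(\ell)=o(1).
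\end{equation}
If $z$ is good, the differences $a-a'$ of its good values cover a ball of a fixed radius in $z^\perp$. By linearity, \eqref{local} then holds uniformly for $w$ in any bounded subset of $z^\perp$. For the other $z$ its left side is bounded.

Let $w(\cdot)$ be a smooth tangent field on $\Sp$, and let $\gamma_z$ be the volume of the Voronoi cell of $z\in Z$. These volumes are comparable to each other. We multiply \eqref{local}, with $w=w(z)$, by $\gamma_z$ and sum over $z$. The result is $o(1)$. The mesh of $Z$ is $s/J=o(s)$, and the projection of $X_{\bar h}(z)$ on $v^\perp$ has the Jacobian $(v\cdot z)\det R(z)+o(1)$ in $z$. Thus the Riemann sums converge uniformly in $\ell$:
\[
s^{-d}\sum_z\gamma_zc_z(\ell)\,Y_{w(z)}(z,v)\cdot\nabla_v\varphi(z,v)\longrightarrow c_\kappa\,\frac{Y_{w(x)}(x,v)\cdot\nabla_v\varphi(x,v)}{(v\cdot x)\det R(x)}.
\]
Here $c_\kappa>0$, and the limit is zero outside $\cL_{h_*}$. Using \eqref{mu} we conclude that
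\[
\iint\bar u(x,v)\,Y_{w(x)}(x,v)\cdot\nabla_v\varphi(x,v)\,dx\,dv=0.
\]
The fields $Y_w(x,\cdot)$, $w\perp x$, are divergence free and span the tangent space at every point of the hemisphere $\{v\cdot x>0\}$. Hence $\bar u$ depends only on the point where the line leaves $K_{h_*}$.

The same argument after reversal, based on \eqref{nojump} with $j=-1$, shows that $\bar u$ depends only on the point where the line enters $K_{h_*}$. In terms of these two points, $\mu$ is equivalent to the product measure on $\partial K_{h_*}\times\partial K_{h_*}$. So $\bar u$ is constant on $\cL_{h_*}$. $\Box$

\subsection{The return to the true dynamics}

We prove Theorem \ref{random}. Start two true orbits from independent lines distributed according to $\mu$, and consider the event that both lines lie in the support of $\psi$. Follow the orbits for $2m_*$ steps. By \eqref{mu} and stationarity, the probability that some angle is less than $1/m_*$ is at most $C/m_*$. The probability that an impact of one orbit is within $8r_J$ of an impact of the other is at most $Cm_*^2r_J^d$. By Proposition \ref{return}, the probability that all angles are at least $1/m_*$ and two impacts of the same orbit are within $8r_J$ is at most
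\[
Cm_*^2\exp\big(CJ^{2/3}\big)\,2^{-dJ}.
\]
All three bounds tend to zero. By Lemma \ref{fresh}, applied to the layer $J$ with one group for each reflection, we may replace the two orbits by two copies of the modified dynamics, independent given $\cF$, with an error $o(1)$ in total variation. Hence
\[
\E\left[\left(\int\psi\cdot\phi\circ T_{h^\omega}^\tau\,d\mu\right)^2\right]=\E\left[\left(\int\psi\,P^\tau\phi\,d\mu\right)^2\right]+o(1),
\]
and the right side tends to zero by Proposition \ref{mix}. $\Box$

\subsection{The category argument}\label{s53}

We prove Theorem \ref{main} by the classical scheme of \cite{OU,Ha}. Let $\phi_1,\phi_2,\dots$ be the polynomials in $(v,p)$ with rational coefficients, and let $\mu_h$ be the normalized restriction of $\mu$ to $\cL_h$. The correlations
\[
\operatorname{Cor}_h(f,g,m):=\int f\cdot g\circ T_h^m\,d\mu_h-\int f\,d\mu_h\int g\,d\mu_h
\]
of continuous functions depend continuously on $h\in\mathcal K$, by dominated convergence. Thus the sets
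\[
\mathcal O_i:=\bigcup_{m\ge1}\left\{h\in\mathcal K:\ |\operatorname{Cor}_h(\phi_a,\phi_b,m)|<1/i\text{ for all }a,b\le i\right\}
\]
are open.

They are also dense. Indeed, let $h_*\in\mathcal K$ be smooth. On $\cL_{h_*}$, each $\phi_a$ is the sum of a constant, a function $\psi$ as in Theorem \ref{random}, and a bounded remainder that is arbitrarily small in $L^1$. The constant does not contribute to the correlations, and the measure of the symmetric difference of $\cL_{h^\omega}$ and $\cL_{h_*}$ tends to zero. Theorem \ref{random} extends by linearity to bounded $\phi$. It shows that $h^\omega\in\mathcal O_i$, with $m=\tau$, with probability tending to one. Since $\|h^\omega-h_*\|_2\le CJ^{-3}$ and the smooth functions are dense in $\mathcal K$, the set $\mathcal O_i$ is dense.

By Baire's theorem, $\bigcap_i\mathcal O_i$ is a dense $G_\delta$ set. For $h$ in it there are times $m_i$ such that $\operatorname{Cor}_h(f,g,m_i)\to0$ for all $f,g$ among the $\phi_a$, and hence for all complex $f,g\in L^2(\mu_h)$. If $g$ is an eigenfunction of $T_h$ with mean zero, then $|\operatorname{Cor}_h(\bar g,g,m)|=\|g\|^2$ for every $m$, so $g=0$. Thus $T_h$ is weakly mixing. $\Box$

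\appendix

\section{The proof of Lemmas \ref{stab} and \ref{kick}}\label{appA}

{\bf The proof of Lemma \ref{stab}.} By Blaschke's rolling theorem, at each boundary point $K_h$ has an inner and an outer tangent ball, of fixed radii. A line that meets a sphere of radius $R$ with the angle $\theta$ has the depth $R(1-\sqrt{1-\theta^2})$ in the ball. The depth is monotone under inclusion, and (i) follows.

For (ii), write $y=p+tv$ and $\tilde y=\tilde p+\tilde t\tilde v$. Then
\[
\tilde y-y=(\tilde t-t)v+O(|\ell-\tilde\ell|)=(\tilde t-t)\tilde v+O(|\ell-\tilde\ell|).
\]
By convexity, $(\tilde y-y)\cdot x\le\tilde h(x)-h(x)$ and $(y-\tilde y)\cdot\tilde x\le h(\tilde x)-\tilde h(\tilde x)$. These two inequalities bound $\tilde t-t$ from above and from below, and give \eqref{st0}. The map $X_h$ is uniformly bi-Lipschitz, and $|X_h(\tilde x)-X_h(x)|\le|\tilde y-y|+C\|h-\tilde h\|_1$. The reflected line is a Lipschitz function of $(v,x,y)$, so \eqref{st1} follows. Next, $D_h(\ell)$ is Lipschitz in $\ell$ and in $h\in C^0(\Sp)$. Under the last assumption in (ii), part (i) therefore gives $\tilde\ell\in\cL_{\tilde h}$ and $\theta_{\tilde h}(\tilde\ell)\ge c\theta$. Estimate \eqref{st1} improves this to $\theta/2$.

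For (iii), the inner ball at $y_j$ and \eqref{refl} give
\[
S\theta_{j+1}=h_{j+1}(x_{j+1})-y_j\cdot x_{j+1}\ge c|x_{j+1}-x_j|^2-\|h_j-h_{j+1}\|_0\ge c\theta_{j+1}^2.\qquad\Box
\]

{\bf The proof of Lemma \ref{kick}.} Compare two values of $(a_1,\dots,a_q)$ in $E$, and denote the differences of all quantities by $\Delta$. Let
\[
e=\sum_{i\le q}\delta r_{k_i}|\Delta a_i|,\qquad r=\max_{i\le q}r_{k_i},
\]
so that $\|\Delta h_i\|_0\le Cre$. Let $\hat y_2$ be the projection of $y_2$ on $z_2^\perp$ when $q=3$. We set $b=|\Delta x_2|$ if $q=1$, $b=|\Delta\ell_2|$ if $q=2$, and $b=|\Delta\ell_3|+|\Delta\hat y_2|$ if $q=3$. We claim that
\[
|\Delta y_i|\le C\theta^{-1}(re+b),\qquad i\le q'.
\]
For $y_1$ this is \eqref{st0}. For $y_q$ with $q\ge2$ it is \eqref{st0} applied to the reversed line $\ell_q$. For $y_2$ with $q=3$ it is \eqref{st0} applied to the line $(z_2,\hat y_2)$. For $y_2$ with $q=1$ it holds because $h_2$ is fixed.

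By Lemma \ref{stab}(iii), $|\Delta v_i|\le C\theta^{-2}(re+b)$ for $i\le q$. By \eqref{refl}, $|\Delta x_i|\le C\theta^{-3}(re+b)$ for $i\le q$. Near $z_i$ the coefficient translates the boundary, so $\delta r_{k_i}|\Delta a_i|\le|\Delta y_i|+C|\Delta x_i|$. Hence $e\le C\theta^{-3}(re+b)$. Since $r\le c\theta^3$, we conclude that
\[
e\le C\theta^{-3}b.
\]
For $q=2$ this is (iii). In all three cases it says that on $E$ the vector $(\delta r_{k_i}a_i)_{i\le q}\in\R^{qd}$ is a $C\theta^{-3}$-Lipschitz function of $x_2$, $\ell_2$ or $(\ell_3,\hat y_2)$, respectively. Such a function increases the $qd$-dimensional volume at most by the factor $C\theta^{-3qd}$. This gives (i) and (ii). For $q=3$ we also use that $\hat y_2$ ranges over a set of diameter $Cr_{k_2}$, which cancels the factor $r_{k_2}^{-d}$. $\Box$

\section{The proof of Lemma \ref{barrier}}\label{appB}

We use an adiabatic invariant of the smooth billiard $T=T_{h_*}$ near the grazing rays. Its existence is classical, see \cite{La,Me,KoP}, and we include a short construction.

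Parametrize a line by $(y,e,\theta)$. Here $y$ is its entry point, with the outer normal $\nu(y)$, $e$ is a unit tangent vector at $y$, and $v=\sqrt{1-\theta^2}\,e-\theta\nu(y)$. By the implicit function theorem, the chord length $S$ and the map $T$ are smooth up to $\theta=0$, where $T$ is the identity. Moreover,
\[
S=2\theta/\varkappa+O(\theta^2),\qquad\theta\circ T=\theta+O(\theta^2),
\]
with $\varkappa=\varkappa(y,e)>0$ the normal curvature. Set $\alpha=e\cdot dy$ and $\lambda=v\cdot dy=\sqrt{1-\theta^2}\,\alpha$. The first variation of the chord length gives $T^*\lambda-\lambda=dS$.

We work with formal power series in $\theta$, and give $\theta$ and $d\theta$ the weight one. The operator $T^*-1$ increases the weight of forms, so $\log T^*$ is well defined. It is a derivation that commutes with $d$, and hence the Lie derivative along a formal $T$-invariant vector field $V$. Note that $\alpha(V)=S+O(\theta^2)$. Define
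\[
I:=\frac{\log T^*}{T^*-1}\,S-\lambda(V).
\]
By Cartan's formula, $dI=d\lambda(V,\cdot)$, and this form is $T$-invariant. As $I=0$ at $\theta=0$, the series $I$ is $T$-invariant as well. Also $\partial_\theta I=\theta(1-\theta^2)^{-1/2}\alpha(V)$, so that $I=2\theta^3/(3\varkappa)+O(\theta^4)$. Truncating the series, we obtain for every $q$ a smooth function $I_q$ such that, for small $\theta$,
\[
cD_{h_*}^{3/2}\le I_q\le CD_{h_*}^{3/2},\qquad|I_q\circ T-I_q|\le C\theta^q.
\]

Take $q=6(A+10)$. Suppose that a path starts in $G_i$ and leaves $G_{i+1}$ within $M+1$ steps. By Lemma \ref{stab}(i), until it does so, $D_{h_*}$ changes by a bounded factor at each step. Hence the path contains a stretch along which $cJ^{-1}\le D_{h_*}\le CJ^{-1/3}$, and over which $I_q$ decreases by at least $cJ^{-i/2}\ge c/J$. On the other hand, $\|h-h_*\|_1\le CJ^{-4}r_{k_0}$ for every body \eqref{h}. On this stretch, two applications of \eqref{st1} give
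\[
|I_q(T_h\ell)-I_q(\ell)|\le|I_q(T_h\ell)-I_q(T\ell)|+CJ^{-q/6}\le CJ^{-2}r_{k_0}+CJ^{-A-10}\le CJ^{-A-10}.
\]
Since $M=J^{A+1}$, the total change of $I_q$ is at most $CJ^{-9}$, a contradiction. The negative times are treated by reversal. $\Box$

\end{document}
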